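\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title{Rank and genus of closed 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each handlebody in a trisection of a closed 4--manifold has genus at least the rank of the fundamental group. We show that this bound cannot always be attained, even by one of the three handlebodies. More precisely, we construct closed, orientable, smooth 4--manifolds with fundamental group of order two, all of whose handle decompositions have at least two 1--handles. Each is homeomorphic to a manifold that needs only one. The obstruction comes from the Seiberg--Witten equations twisted by the double cover.
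\end{abstract}

\section{Introduction}

In \cite{RT}, Hyam Rubinstein and Stephan Tillmann extended Heegaard splittings and the trisections of Gay and Kirby \cite{GK} to all dimensions. They also proposed an analogue of Heegaard genus for a closed 4--manifold $Z$. Their \emph{multisection genus} is the lexicographic minimum of
\[
\big(\,g(H_0),\; g(H_1),\; g(H_2),\; g(H_0\cap H_1\cap H_2)\,\big)
\]
over all trisections $Z=H_0\cup H_1\cup H_2$, where the three 1--handlebodies may have different genera. Each $H_i$ carries the fundamental group, so the leading entry is at least the rank of $\pi_1(Z)$. This paper shows that it can be larger, even when the fundamental group has order two.

All manifolds are smooth, which in dimension four is equivalent to being piecewise linear. All 4--manifolds are oriented, and $\ov Z$ denotes $Z$ with the opposite orientation.

\begin{definition}[1--handle number]
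For a closed, connected manifold $Z$, let $h_1(Z)$ be the least number of 1--handles in a handle decomposition of $Z$.
\end{definition}

A trisection gives a handle decomposition whose 0-- and 1--handles form $H_0$. Conversely, a handle decomposition with a single 0--handle gives a trisection with this property \cite{GK,MSZ}. So $h_1(Z)$ is the leading entry of the multisection genus, and the inequality in question is
\begin{equation}\label{eq:rank}
h_1(Z)\;\ge\;\rank\pi_1(Z).
\end{equation}

\medskip
\textbf{Example.} (Spun projective spaces.) Surgery on a circle in $S^1\times S^3$ representing twice the generator gives two rational homology spheres $Q$ and $Q'$, one for each framing. Both have fundamental group $\Z/2$, and exactly one of them is spin. Both have trisections with genera $(1,1,1,3)$ \cite{Meier}. Hence equality holds in \eqref{eq:rank} for these manifolds, and for their connected sums with copies of $S^2\times S^2$, $\mathbb{C}P^2$ and $\ov{\mathbb{C}P^2}$.

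\medskip
\textbf{Rank versus genus.}
In dimensions five and higher, \eqref{eq:rank} is an equality, by handle trading \cite{Wall}. In dimension three, $h_1$ is the Heegaard genus. Here the inequality was shown to be strict for some Seifert fibred spaces by Boileau and Zieschang \cite{BZ}, and for some hyperbolic manifolds by Li \cite{Li}. By geometrisation, this requires infinite fundamental group.

In dimension four, Casson observed that some contractible manifolds with boundary need 1--handles; see \cite[Problem 4.18]{Kirby}. That problem asks whether equality holds in \eqref{eq:rank} for closed, simply connected 4--manifolds. It is recorded as open in \cite{Man}, and many candidate counterexamples have been eliminated (see \cite{LY} and its references). The corresponding bound for the genus of the central surface is studied by Chu and Tillmann \cite{CT}. We know of no earlier closed 4--manifold, with any fundamental group, for which \eqref{eq:rank} was shown to be strict.

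\medskip
\textbf{Existence (\S\ref{sec:construction}, \S\ref{sec:proofs}).}
Our main result gives a negative answer to the analogue of Kirby's problem for the smallest non-trivial group.

\begin{theorem}\label{thm:main}
There are infinitely many closed, connected, orientable 4--manifolds $X$ with $\pi_1(X)\cong\Z/2$, such that every handle decomposition of $X$ has at least two 1--handles and at least two 3--handles.
\end{theorem}

\textbf{Sketch of proof.}
If $X$ has a single 1--handle, then the exterior of a generating circle has only handles of index at most two. The double of this exterior then has a metric of positive scalar curvature. We rule this out by counting Seiberg--Witten monopoles twisted by the double cover. The count is multiplicative under the gluings that occur, so it suffices to make it non-zero for both orientations of $X$.

Surface bundles over surfaces are symplectic with both orientations, but have large fundamental group. Lefschetz singularities kill the fundamental group, but are only compatible with one orientation. We use a single singularity, and close up the manifold by a free involution of the fibre that preserves the vanishing cycle. This turns the thimble into a projective plane. Deleting a neighbourhood of this plane leaves a manifold $U$ bounded by a lens space. In $U$ the vanishing cycle still has order at most two, and this suffices to reduce the fundamental group to $\Z/2$. The key point is that the deletion also restores the invariant of the \emph{opposite} orientation. Indeed, a fibre sum of $\ov U$ differs only near a circle from a manifold with symplectic double cover (Lemma~\ref{lem:compare}). The manifold $X$ is the double of $U$. \qed

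\medskip
\textbf{Twisted monopoles (\S\ref{sec:gauge}).}
The idea of detecting 1--handles by gauge theory in both orientations is due to Yasui \cite{Yasui}. He showed that a closed 4--manifold without 1--handles and with $b^\pm\not\equiv 1 \pmod 4$ cannot be symplectic with both orientations. We use the real Seiberg--Witten equations of Tian and Wang \cite{TW}, which for free involutions are Nakamura's $\mathrm{Pin}^-(2)$--monopole equations \cite{N1,N2}. Their degree was introduced by Miyazawa \cite{Miy} and developed further by Baraglia \cite{Bar}. The gluing arguments in \S\ref{sec:gauge} adapt those of Bauer \cite{Bauer} and of Morgan, Szab\'o and Taubes \cite{MST}. The new ingredients are the manifold $U$ and the proof that its degree is non-zero in both orientations.

\medskip
\textbf{Invariants (\S\ref{sec:invariants}).}
The extra 1--handle cannot be seen by any topological invariant.

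\begin{corollary}\label{cor:genus}
In every trisection of one of our manifolds $X$, all three handlebodies have genus at least two, and the central surface has genus at least $\chi(X)+4$. However, $X$ is homeomorphic to a manifold of multisection genus $(1,1,1,\chi(X)+1)$. In particular, $h_1$ is not a homeomorphism invariant of closed 4--manifolds.
\end{corollary}

The double cover is essential to our argument, and we do not settle the simply connected case of Kirby's problem. Nor do we determine $h_1(X)$.

\begin{question}
Does the universal cover of $X$ need 1--handles? Is $h_1$ unbounded on closed 4--manifolds with fundamental group $\Z/2$?
\end{question}

\section{Construction of the examples}\label{sec:construction}

We first modify a surface bundle so that its fundamental group is normally generated by the square of one curve (\S\ref{sec:bundle}). We then define $X$ (\S\ref{sec:fold}), compare its halves with a symplectic manifold (\S\ref{sec:compare}) and compute some Betti numbers (\S\ref{sec:betti}). Our reference for handles and Lefschetz fibrations is \cite{GS}. Fibrations with one singular fibre go back to Korkmaz and Ozbagci \cite{KO}, and the regluing below is a pair of Luttinger surgeries of the kind used in \cite{FPS}.

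\subsection{A modified surface bundle}\label{sec:bundle}

Let $F$ be the orientation double cover of the closed non-orientable surface of Euler characteristic $-4$, with covering involution $\tau$. So $F$ has genus five. Let $c\subset F$ be the preimage of a one-sided simple closed curve with non-orientable complement. Then $c$ is a non-separating curve. Choose a $\tau$--invariant annular neighbourhood $A$ of $c$, an area form $\omega_F$ with $\tau^*\omega_F=-\omega_F$, and an area preserving, left-handed Dehn twist $t$ supported in $A$.

Choose disjoint one-holed tori $P_1,\dots,P_5\subset F$ and simple closed curves $x_i,y_i\subset P_i$ meeting transversely once, such that $x_1=c$ and $A\subset P_1$. We call these ten curves \emph{standard}. They normally generate $\pi_1(F)$.

\begin{lemma}\label{lem:flux}
Let $G$ be the group of area preserving diffeomorphisms with compact support in $F\setminus P_5$. Some product $w$ of commutators in $G$ is joined to $t$ by an isotopy in $G$ of zero flux.
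\end{lemma}

\begin{proof}
By Moser's theorem, $\pi_0(G)$ is the mapping class group of a surface of genus four with one boundary component. This group is perfect \cite[\S5.1]{FM}, so some product of commutators is isotopic to $t$ in $G$. Every $v\in H^1_c(F\setminus P_5;\R)$ is the flux of an isotopy from the identity to some $f_v\in G$. For $f\in G$, the commutator $[f,f_v]$ is then isotopic to the identity with flux $f_*v-v$. These elements generate $H^1_c(F\setminus P_5;\R)$, so further commutators cancel the flux.
\end{proof}

A \emph{block} is a triple $(f,f',k)$, where $f$ and $f'$ are area preserving diffeomorphisms with compact support in $F\setminus P_k$. Take the following list of blocks:
\begin{enumerate}
\item[(a)] blocks $(f,f',5)$, one for each commutator $[f,f']$ in $w$;
\item[(b)] for each standard curve $z\subset P_i$, a block $(f,\mathrm{id},k)$, where $k\notin\{1,i\}$ and $f(c)$ is isotopic to $z$ in $F\setminus P_k$;
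\item[(c)] for each standard curve $z\subset P_i$, a block $(t_z,\mathrm{id},k)$, where $k\neq i$ and $t_z$ is a Dehn twist about $z$;
\item[(d)] any number of blocks $(\mathrm{id},\mathrm{id},5)$.
\end{enumerate}
Let $h$ be the total number of blocks. Let $S$ be the boundary connected sum of a disc $S_0$ with $h$ one-holed tori, one for each block. For each such torus $T$, fix generators $a,b$ of $\pi_1(T)$, based on $T\cap S_0$, with $[a,b]$ the boundary loop. Form the flat $F$--bundle over $S$ that is trivial over $S_0$ and has monodromies $f$ and $f'$ along $a$ and $b$. We order the blocks so that the monodromy around $\partial S$ is $w$.

Over the torus $T$ of a block $(f,f',k)$, the bundle contains the product $P_k\times T$. Let $\varphi$ be a diffeomorphism of $T$ that is the identity near $\partial T$, preserves an area form $\omega_S$ on $S$, and induces
\[
\varphi(a)=b^{-1},\qquad \varphi(b)=ba.
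\]
Cut along $x_k\times T$ and reglue by $\mathrm{id}\times\varphi$. This replaces $P_k\times T$ by a $T$--bundle over $P_k$ with monodromy $\varphi^{\pm1}$ along $y_k$. Doing so for every block gives a 4--manifold $E$. The regluing does not change the boundary. It preserves the closed forms $\omega_F$ and $\omega_S$, and the splitting of the tangent bundle into two oriented plane bundles. We have $\chi(E)=8(2h-1)$.

\begin{lemma}\label{lem:E}
The group $\pi_1(E)$ is normally generated by $c^2$, and $H_1(E;\Z)=0$.
\end{lemma}

\begin{proof}
By Van Kampen's theorem, $\pi_1(E)$ is generated by $\pi_1(F)$ and the loops $a,b$ of all blocks, taken in $\{p\}\times T$ with $p\in\partial P_k$. In each block, conjugation by $y_k$ acts on $\langle a,b\rangle$ as $\varphi^{\pm1}$, and conjugation by $a$ acts on $\pi_1(F\setminus \Int P_k,p)$ as $f^{\pm1}$.

Pass to the quotient in which $c^2=1$. The blocks (b) make every standard curve conjugate to $c^{\pm1}$, so all standard curves have trivial square. In particular $y_k^2=1$, and hence $\varphi^2$ fixes $a$ and $b$ in every block. Now $\varphi^2(b)=bab^{-1}$ gives $a=b$, and then $\varphi^2(a)=a^{-1}b^{-1}$ gives $a^3=1$.

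In the block (c) belonging to $z$, there are based loops $z$ and $z'$ with $t_z(z)=z$ and $t_z(z')=z'z^{\pm1}$. So $a^3=1$ implies $z^3=1$, and therefore $z=1$. Thus $\pi_1(F)$ dies. Then $\varphi$ itself fixes $a$ and $b$ in every block, which forces $a=b=1$.

In $H_1(E;\Z)$, the blocks (c) kill the standard curves, and the relations $\varphi(a)=a$ and $\varphi(b)=b$ kill the remaining generators.
\end{proof}

\subsection{Folding gives fundamental group of order two}\label{sec:fold}

Split $\partial S$ into two arcs $I$ and $I'$, with $I$ contained in the interior of $\partial S\cap \partial S_0$. Choose points $s_0\in \Int I$ and $s_1\in \Int I'$ close to the same endpoint of $I$. Let $J$ be obtained from $E$ by attaching a 2--handle $\mathcal H$ along $c\times\{s_1\}$, with framing $-1$ relative to the fibre. This adds a positive Lefschetz critical point and cancels the monodromy. Using the isotopy of Lemma~\ref{lem:flux}, we identify $\partial J=F\times S^1$, extending the trivialisation over $I$. Since the flux is zero, we have:
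\begin{equation}\label{eq:tori}
\text{for each closed curve $x\subset F\setminus A$, the torus $x\times S^1$ lies in $\partial E$ and $\textstyle\int_{x\times S^1}\omega_F=0$.}
\end{equation}
Let $\Delta\subset J$ be the union of the core of $\mathcal H$ with $c\times\beta$, where $\beta$ is a short properly embedded arc in $S_0$ from $s_1$ to $s_0$. This is a Lefschetz thimble with boundary $c\times\{s_0\}$. Building $J$ inwards from its boundary, one first attaches a 2--handle with core $\Delta$. What remains is $E$ with a collar removed. So the exterior of $\Delta$ in $J$ is a copy of $E$.

Suppose a 4--manifold $Z$ has boundary $F\times S^1$. Its \emph{fold} $Z/\tau$ is obtained by identifying $(x,s)$ with $(\tau x,s)$ in the boundary. Since $\tau$ is free and reverses orientation, this is a closed, oriented 4--manifold. It is double covered by two copies of $Z$ glued along $\tau\times\mathrm{id}$, and we write $\ell$ for the class of this cover.

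Let $W=J/\tau$. The image $R$ of $\Delta$ in $W$ is a projective plane. Its preimage in the double cover is a union of two thimbles, and hence a sphere of self-intersection $-2$. Let $B$ be a tubular neighbourhood of $R$ and let $L=\partial B$. Then $L$ is double covered by $\R P^3$, and $\pi_1(L)\cong\Z/4$. Define
\[
U=W\setminus\Int B,\qquad X=U\cup_L\ov U .
\]
We have $\chi(U)=\chi(E)$. So $\chi(X)=16(2h-1)$, which takes infinitely many values as the number of blocks (d) varies.

\begin{proposition}\label{pro:pi1}
Each of $U$, $W$ and $X$ has fundamental group $\Z/2$.
\end{proposition}

\begin{proof}
The curve $c$ in a fibre over a point near $\beta$ is a push-off of a circle in $\Delta$. It is therefore homotopic in $U$ to a loop in $L$ on which $\ell$ vanishes, and so $c^2=1$ in $\pi_1(U)$. By Lemma~\ref{lem:E}, the map $\pi_1(E)\to\pi_1(U)$ is trivial. The double cover of $U$ consists of two copies of the exterior of $\Delta$, glued along a connected 3--manifold, and so it is simply connected. The other two cases follow from Van Kampen's theorem, since $\pi_1(L)$ maps onto both $\pi_1(U)$ and $\pi_1(B)$.
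\end{proof}

\subsection{Comparison with a symplectic manifold}\label{sec:compare}

Let $E\cup_{I'}\ov E$ be the double of $E$ along the part of its boundary over $I'$. Its boundary is the product of $F$ with the double of $I$, so we can define
\[
M=(E\cup_{I'}\ov E)/\tau .
\]
Extend $\omega_S$ to an area form on the doubled base that agrees with $-\omega_S$ on the tori in $\ov S$. Then $\omega=\omega_F+\omega_S$ is a symplectic form on $E\cup_{I'}\ov E$, and it is a product near the boundary. Taking $\omega$ on one sheet and $-\omega$ on the other gives a symplectic form on the double cover of $M$. The covering involution reverses its sign.

Suppose two 4--manifolds $Z$ and $Z'$ have double covers, and each contains a circle on which the cover is non-trivial. We write $Z\#_\gamma Z'$ for a manifold obtained by deleting tubular neighbourhoods of these circles, and gluing by the restriction of an orientation reversing diffeomorphism between the neighbourhoods.

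\begin{lemma}\label{lem:compare}
Let $\ov U{}^\circ$ be the complement in $\ov U$ of the interior of a neighbourhood $F\times D^2$ of a fibre in the collar of $\partial \ov J$. There is a diffeomorphism
\[
M\#_\gamma B\;\cong\;\ov U{}^\circ\cup_Y J,\qquad Y=F\times S^1,
\]
that respects orientations and double covers and is the identity on $L$. The core $R$ of $B$ meets $Y$ in $c\times\{s_0\}$. Some fibre in $Y$, and all tori $x\times S^1\subset Y$ with $x\subset F\setminus A$, lie in the summand $M$. These tori have zero $\omega$--area.
\end{lemma}

\begin{proof}
We describe $M'=(J\cup_{I'}\ov J)/\tau$ in two ways. It contains disjoint copies of $B$ and $\ov B$.

First, let $Y$ be a parallel copy of $\partial J$ in the interior of $J$. Replacing the part of $J$ inside $Y$ by $F\times D^2$ turns $J\cup_{I'}\ov J$ into $\ov J$, and hence $M'$ into $\ov W$. Therefore $M'\setminus\Int\ov B\cong \ov U{}^\circ\cup_Y J$.

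Second, let $M_1$ be obtained from $E$ by folding only $F\times I$. Then $M$ is the double of $M_1$, and $M'$ is the double of $M_1\cup\mathcal H$. Let $I''\subset I'$ be a short arc that starts at an endpoint of $I$ and has $s_1$ in its interior. The image of $A\times I''$ in $\partial M_1$ is a solid torus $V$. Its core $\gamma$ is the image of $c$ in the folded end fibre, so $\ell$ is non-trivial on $\gamma$. The attaching circle of $\mathcal H$ bounds a M\"obius band in $V$ with core $\gamma$.

Take a collar $V\times[0,1]\subset M_1$ with $V=V\times\{1\}$, and let $B'=(V\times[0,1])\cup\mathcal H$. Pushing the M\"obius band into the collar and adding the core of $\mathcal H$ gives $R$. Thus $B'$ is a disc bundle over $R$, and we take $B$ to be a smaller concentric one. Let $V'\subset\partial B'$ be the result of the surgery on $V$.

The double of $V\times[0,1]$ along $V$ is a tubular neighbourhood of $\gamma$ in $M$. One obtains $M'$ by replacing it with $B'\cup_{V'}\ov{B'}$. The latter is the closed manifold $B'\cup_\partial\ov{B'}$ cut open along the solid torus $\partial B'\setminus\Int V'$, and so it is the exterior of a circle in that manifold. Hence
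\[
M'\cong M\#_\gamma\big(B'\cup_\partial\ov{B'}\big).
\]
Deleting $\Int\ov B$ from the second summand leaves $B'$ with a collar attached. So $M'\setminus\Int\ov B\cong M\#_\gamma B$. The remaining claims follow from these descriptions and \eqref{eq:tori}.
\end{proof}

\subsection{Twisted Betti numbers}\label{sec:betti}

A double cover $\ell$ of a 4--manifold $Z$ defines local systems $\Z_\ell$ and $\R_\ell$. Cohomology with coefficients in $\R_\ell$ is the anti-invariant cohomology of the cover. Let $b^\pm_\ell(Z)$ be the dimensions of maximal positive and negative definite subspaces for the intersection form on $H_2(Z;\R_\ell)$. For example, $b^+_\ell(B)=0$ and $b^-_\ell(B)=1$. The manifolds $L$ and $S^1\times S^2$, with their non-trivial double covers, have no $\R_\ell$--cohomology. So $H^*(\,\cdot\,;\R_\ell)$ and $b^\pm_\ell$ are additive under gluing along them.

\begin{lemma}\label{lem:betti}
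If $Z$ is one of $M$, $M\#_\gamma B$, $W$, $U$ and $\ov U$, then $H^1(Z;\R_\ell)=0$ and $b^+_\ell(Z)$ is even and positive.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:E} and Proposition~\ref{pro:pi1}. By duality, it gives $b^+_\ell+b^-_\ell=\chi$ in each case. For the closed manifolds we also have $b^+_\ell-b^-_\ell=\sigma$, since the signature is multiplicative under covers.

As $M$ is a double, $\sigma(M)=0$. So $b^+_\ell(M\#_\gamma B)=b^+_\ell(M)=\chi(M)/2=4(4h-1)$.

The closed manifold $\widehat J=J\cup(F\times D^2)$ is almost complex, since it is a Lefschetz fibration modified by regluings that preserve the oriented splitting of the tangent bundle. Hence $\chi(\widehat J)+\sigma(\widehat J)\equiv0\pmod 4$. We have $\chi(W)=\chi(\widehat J)+8$, and $\sigma(W)=\sigma(\widehat J)$ by Novikov additivity. Therefore $b^+_\ell(U)=b^+_\ell(W)$ is even. Since $\chi(U)$ is even, so is $b^+_\ell(\ov U)=b^-_\ell(U)$.

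Finally, the planes tangent to $F$ form a bundle over $U$ with orientation character $\ell$. Its twisted Euler class is non-zero on a fibre. So the non-degenerate form on $H_2(U;\R_\ell)$ has a non-zero class of square zero, and hence is indefinite.
\end{proof}

\section{Twisted monopoles}\label{sec:gauge}

We define the degree and show that it is multiplicative (\S\ref{sec:degree}). We then treat fibre sums (\S\ref{sec:fibre}) and symplectic manifolds (\S\ref{sec:taubes}).

Let $\widetilde Z\to Z$ be a double cover with involution $\iota$. A \emph{twisted structure} $\s$ on $Z$ is a $\mathrm{spin}^c$ structure on $\widetilde Z$, together with an anti-linear isometric involution of the spinor bundle that covers $\iota$ and is compatible with Clifford multiplication. The twisted equations are the Seiberg--Witten equations on $\widetilde Z$ for invariant connections and spinors. Over any region where the cover is trivialised, they are the ordinary equations.

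We recall the following from \cite{N1,N2}. If twisted structures exist, their isomorphism classes form a torsor over $H^2(Z;\Z_\ell)$. Each has a class $c_1(\s)\in H^2(Z;\Z_\ell)$, and $c_1(\s+e)=c_1(\s)+2e$. Connections form an affine space over $\Omega^1(Z;i\R_\ell)$. The gauge group consists of the maps $u\colon\widetilde Z\to S^1$ with $u\circ\iota=\bar u$, and its group of components is $H^1(Z;\Z_\ell)$.

\subsection{The degree is multiplicative}\label{sec:degree}

\begin{definition}[Admissible manifold]
A closed, connected, oriented Riemannian 3--manifold with a double cover is \emph{acyclic} if it has positive scalar curvature and no $\R_\ell$--cohomology. A compact, connected 4--manifold $Z$ with a non-trivial double cover is \emph{admissible} if $H^1(Z;\R_\ell)=0$ and all boundary components are acyclic.
\end{definition}

Give $S^1\times D^3$ and $B$ metrics of positive scalar curvature that are products near the boundary. For $B$, use a connection metric over the round projective plane whose fibres are small discs of non-negative curvature. The resulting boundaries $S^1\times S^2$ and $L$ are the only acyclic manifolds we need. For both, $H^2(\,\cdot\,;\Z_\ell)\cong H_1(\,\cdot\,;\Z_\ell)=0$. So twisted structures can always be glued along them.

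Let $Z$ be admissible with twisted structure $\s$, and let $Z^+$ be $Z$ with cylindrical ends attached. Choose a connection $A_0$ that is translation invariant on the ends and has flat determinant there. For $p>4$, define
\[
\mu\colon L^p_1\to L^p,\qquad
\mu(a,\phi)=\big(d^*a,\;F^+_{A_0+a}-q(\phi),\;D_{A_0+a}\phi\big),
\]
where $q$ is the usual quadratic map. On each end, the linearisation at zero has the form $\partial_r+\mathcal A$ with $\mathcal A$ self-adjoint. The operator $\mathcal A$ is invertible, by the cohomological hypothesis and the Lichnerowicz formula. So $\mu$ is a Fredholm map. The operator $d^*+d^+$ is injective with cokernel of dimension $b^+_\ell(Z)$ \cite{APS}. Thus the index of $\mu$ satisfies
\begin{equation}\label{eq:index}
\ind(\s)=\ind_\R D_{A_0}-b^+_\ell(Z),\qquad \ind(\s+e)-\ind(\s)=c_1(\s)\cdot e+e\cdot e ,
\end{equation}
where the second formula follows from the index theorem.

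If $\ind(\s)=0$, let $\deg(Z,\s)$ be the absolute value of the signed count of $\mu^{-1}(\zeta)$, where $\zeta$ is a smooth regular value supported in $Z$. Such values exist by unique continuation and the Sard--Smale theorem. The signs come from the determinant line bundle over the contractible domain of $\mu$. If $\ind(\s)\ne0$, put $\deg(Z,\s)=0$.

\begin{proposition}\label{pro:mult}
The degree is finite and depends only on $Z$, $\s$ and the boundary metric. If $Z$ is the union of two admissible manifolds $Z_1$ and $Z_2$ along a boundary component, then
\[
\deg(Z,\s)=\deg(Z_1,\s|_{Z_1})\,\deg(Z_2,\s|_{Z_2}).
\]
\end{proposition}

\begin{proof}
Insert a cylinder of length $T$ between $Z_1$ and $Z_2$, and let $\rho$ be the distance from $Z_1\sqcup Z_2$. Suppose $\mu(a,\phi)=\zeta$, where $\zeta$ is smooth and supported in $Z_1\sqcup Z_2$. We first give estimates with constants independent of large $T$.

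Since $d^*+d^+$ is injective with closed range on each $Z_i^+$, slowly varying cut-off functions give
\begin{equation}\label{eq:inj}
\|a\|_{L^p_1}\le C\,\|(d^*+d^+)a\|_{L^p}.
\end{equation}
The same inequality holds with a weight $e^{\delta\rho}$ for small $\delta$. Let $m=\sup|\phi|$. On the cylinders, the scalar curvature is positive and $\zeta=0$. There the Weitzenb\"ock formula gives $d^*d|\phi|^2+\kappa|\phi|^2\le0$ for some $\kappa>0$. By the maximum principle, $|\phi|\le Cm\,e^{-\delta\rho}$. So \eqref{eq:inj} and the Sobolev inequality give $\sup|a|\le C(1+m^2)$. At a maximum of $|\phi|$, the Weitzenb\"ock formula now gives
\[
m^4\le C\big(m^2+(1+\sup|a|)\,m\big)\le C(m+m^2+m^3).
\]
Hence $m$ is bounded. By the weighted form of \eqref{eq:inj} and elliptic regularity, all solutions are uniformly bounded and decay exponentially in $\rho$ at a uniform rate.

The same estimates hold on a single admissible manifold, for compact families of metrics, base connections and values $\zeta$. So the solution sets are compact, and the usual cobordism argument proves the first claim.

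For the second claim, the index is additive, so we may assume that $\ind(\s)=0$. Take $\zeta=\zeta_1+\zeta_2$ with $\zeta_i$ regular on $Z_i^+$. By the estimates, as $T\to\infty$ every solution becomes $L^p_1$--close to the splice of a pair of solutions $(\xi_1,\xi_2)$ on $Z_1^+$ and $Z_2^+$. If one of the two indices is negative, there are no pairs, and both sides of the formula vanish.

Otherwise both indices are zero, and there are finitely many pairs. The linearisations at the $\xi_i$ are invertible, so those at the splices are uniformly invertible. By the inverse function theorem, for large $T$ there is exactly one solution in a ball of fixed radius about each splice. Gluing determinant lines along the path $(\lambda\xi_1,\lambda\xi_2)$, $0\le\lambda\le1$, shows that its sign is the product of the signs of $\xi_1$ and $\xi_2$, up to an overall sign. The linear gluing used here is explained in \cite[Chapters 3--5]{Don}.
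\end{proof}

Suppose that $\ind(\s)=0$ and that $b^+_\ell(Z)$ is even and positive. For a generic compactly supported self-dual form $\eta$, the value $\zeta=(0,\eta,0)$ is regular and no solution has $\phi=0$. The solutions then come in pairs $(a,\pm\phi)$. These pairs are the gauge equivalence classes of monopoles, because $H^1(Z;\Z_\ell)\cong\Z/2$ is generated by the gauge transformation $-1$. This transformation acts on the determinant line by $(-1)^{\ind_\R D_{A_0}}$, which is $+1$ by \eqref{eq:index}. So the two solutions in a pair have the same sign. Writing $n(Z,\s)\in\Z/2$ for the number of pairs, we have
\begin{equation}\label{eq:n}
\deg(Z,\s)\equiv 2\,n(Z,\s)\pmod 4 .
\end{equation}

\begin{lemma}\label{lem:psc}
Suppose that $Z$ is admissible and $Z^+$ has positive scalar curvature.
\begin{enumerate}
\item If $b^+_\ell(Z)=0$ and $c_1(\s)$ is torsion, then $\ind(\s)=0$ and $\deg(Z,\s)=1$.
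\item If $b^+_\ell(Z)>0$, then $\deg(Z,\s)=0$ for all $\s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\zeta=(0,\eta,0)$ with $\eta$ small, the Weitzenb\"ock formula forces $\phi=0$. In case (2), a generic $\eta$ admits no such solution. In case (1), choose $A_0$ with flat determinant and $\eta=0$. The only solution is zero, and both $d^*+d^+$ and $D_{A_0}$ are invertible.
\end{proof}

In particular, $S^1\times D^3$ has degree one. So deleting a neighbourhood of a circle on which $\ell$ is non-trivial changes neither the index nor the degree. It also does not change $H^2(\,\cdot\,;\Z_\ell)$. By the Mayer--Vietoris sequence, twisted structures on $M\#_\gamma B$ correspond bijectively to pairs $(\s_M,\s_B)$ of twisted structures on $M$ and $B$. Proposition~\ref{pro:mult} gives
\begin{equation}\label{eq:sum}
\deg\big(M\#_\gamma B,(\s_M,\s_B)\big)=\deg(M,\s_M)\,\deg(B,\s_B).
\end{equation}

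The interior of $B$ is the quotient of the quadric $z_1^2+z_2^2+z_3^2=-1$ in $\mathbb C^3$ by complex conjugation. The canonical $\mathrm{spin}^c$ structure of the quadric gives a twisted structure $\s_0$ on $B$ with $c_1(\s_0)=0$. The group $H^2(B;\Z_\ell)\cong\Z$ is negative definite, so by \eqref{eq:index} every other twisted structure has negative index. Hence
\begin{equation}\label{eq:B}
\deg(B,\s_0)=1,\qquad \deg(B,\s_B)=0\ \text{ if }\s_B\ne\s_0 .
\end{equation}

\subsection{Fibre sums}\label{sec:fibre}

Let $Y=F\times S^1$, and let $\ft$ be the $\mathrm{spin}^c$ structure on $Y$ whose first Chern class is $8$ on the fibre and zero on all tori $x\times S^1$. A \emph{piece} is a compact, connected 4--manifold with a possibly trivial double cover, and with one boundary component identified with $\pm Y$. We require that the cover is trivialised over this component, and that all other boundary components are acyclic.

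The next result is the product formula of \cite{MST} in our setting. The equations on the neck are untwisted, so the analysis there is that of \cite{KM}.

\begin{proposition}\label{pro:fibre}
To each piece $Z_i$, with a twisted structure $\s_i$ extending $\ft$, one can assign a number $N(Z_i,\s_i)\in\Z/2$ with the following properties. Suppose that $Z=Z_1\cup_Y Z_2$ is admissible and that $b^+_\ell(Z)$ is even and positive.
\begin{enumerate}
\item If $n(Z,\s)=1$ and $c_1(\s)$ is $8$ on the fibre, then $\s|_Y=\ft$.
\item Summing over all $\s$ of index zero with $\s|_{Z_i}\cong\s_i$ for $i=1,2$, we have
\[
\sum_\s n(Z,\s)=N(Z_1,\s_1)\,N(Z_2,\s_2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first note why the twisting does not affect the analysis. Twisted solutions are ordinary solutions on the double cover, and the twisted linearised operators are direct summands of the ordinary ones. So the energy identity, the compactness theorems and the Fredholm theory are inherited. Regularity at irreducible solutions is achieved by varying $\eta$ in a ball, over which the cover is trivial. An acyclic end has a unique critical point, which is non-degenerate with stabiliser $\pm1$. Its Chern--Simons--Dirac functional is single valued, so there are no non-constant trajectories, and no energy is lost along such an end.

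(1) If $c_1(\s)$ is non-zero on an embedded torus in $Y$, then $Y$ has a metric for which there are no critical points \cite[\S40.1]{KM}. Stretching the neck then leaves no solutions on $Z$. Since $H^2(Y;\Z)$ is torsion free, the claim follows.

(2) For a suitable product metric, $(Y,\ft)$ has exactly one critical point $\alpha$, and it is irreducible and non-degenerate \cite[Lemma 2.2]{KM2}. By \cite[\S15]{KM}, there is a small tame perturbation that preserves this property and makes all spaces of trajectories regular. Along a loop of configurations with class $u\in H^1(Y;\Z)$, the index is $(u\cup c_1(\ft))[Y]$, and the functional increases by $2\pi^2$ times this number \cite[\S4.1, \S14.4]{KM}. A non-constant trajectory from $\alpha$ to itself would therefore have negative index. By regularity, there is none.

Attach cylindrical ends to a piece $Z_i$, use this perturbation on the end modelled on $Y$, and fix a metric and a generic $\eta$. Consider the solutions for $\s_i$ that are asymptotic to $\alpha$ and have index zero. They all have the same topological energy. Since no trajectory can break off, the compactness theorem \cite[\S24.6]{KM} shows that there are finitely many up to gauge. Let $N(Z_i,\s_i)$ be their number modulo two.

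Now fix $\s$ as in the statement and give $Z$ a neck of length $T$. As $b^+_\ell(Z)\ge2$, generic paths of perturbations avoid reducible solutions. So $n(Z,\s)$ can be computed with the chosen data on the pieces and the neck. As $T\to\infty$, solutions converge to pairs of solutions on the two pieces, again because there are no non-constant trajectories. The two indices are non-negative by regularity and have sum zero, so both vanish.

Conversely, $\alpha$ has trivial stabiliser, so the limits of such a pair are identified in a unique way. The pair therefore determines a twisted structure on $Z$. By the gluing theorem at a non-degenerate critical point \cite[\S\S18--19, \S26.1]{KM}, for large $T$ it is approximated by exactly one solution, and this solution is regular. Thus $n(Z,\s)$ counts the pairs that determine $\s$. Summing over $\s$ gives the formula.
\end{proof}

\subsection{The symplectic case}\label{sec:taubes}

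The following is Taubes' theorem in the presence of a real structure; compare \cite{N3}.

\begin{lemma}\label{lem:taubes}
The manifold $M$ has a twisted structure $\fk$ of index zero such that $c_1(\fk)$ is $\pm8$ on the fibre and $n(M,\fk)=1$. If $\s\neq\fk$ has index zero and $c_1(\s)\cdot[\omega]=c_1(\fk)\cdot[\omega]$, then $n(M,\s)=0$.
\end{lemma}

\begin{proof}
Choose an almost complex structure on $\widetilde M$ that is compatible with $\omega$ and reversed by $\iota$. The map $\psi\mapsto\ov{\iota^*\psi}$ on $\Lambda^{0,*}$ turns the canonical $\mathrm{spin}^c$ structure into a twisted structure $\fk$. The value on the fibre is given by the adjunction formula.

Taubes \cite{T1,T2} perturbs the equations using the curvature of the canonical connection and a large multiple of $\omega$. This perturbation is compatible with the involution. He proves that, for a sufficiently large multiple, a $\mathrm{spin}^c$ structure with the canonical value of $c_1\cdot[\omega]$ has a solution only if it is the canonical one. In that case the solution is unique up to gauge, irreducible and non-degenerate.

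The canonical solution is invariant, so it is a twisted solution for $\fk$. It is non-degenerate as such, since the twisted linearisation is a summand of an invertible operator. Any twisted solution with the given value of $c_1\cdot[\omega]$ is isomorphic to it as an ordinary solution. An irreducible solution is fixed by at most one compatible anti-linear lift of $\iota$, so this isomorphism respects the twisted structures. Both claims follow.
\end{proof}

\section{Handles and trisections}\label{sec:proofs}

We now show that $U$ has non-zero degree in both orientations, and deduce the results stated in the introduction.

\subsection{Both orientations have non-zero degree}

\begin{proposition}\label{pro:both}
Each of $U$ and $\ov U$ has a twisted structure of non-zero degree.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{pro:fibre} several times. Each time, we trivialise the cover over $Y$ so that $c_1$ is $+8$ on the fibre. Suppose $\s_*$ is one term of the sum in that proposition. By the Mayer--Vietoris sequence, the other terms have the form $\s_*+\PD(z)$, where $z=j[F]+x\times[S^1]\in H_2(Y;\Z)$. By \eqref{eq:index}, such a structure has index $8j$. So only classes $z=x\times[S^1]$ with $x\in H_1(F;\Z)$ occur.

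\smallskip
\emph{Step 1.} Let $C$ be the folded collar $(F\times S^1\times[-1,1])/(\tau,\mathrm{id},-1)$. The manifold $M$ contains both $C$ and a neighbourhood $F\times D^2$ of a fibre. Near the boundary of either, $\omega$ is a product, so it vanishes on the classes $x\times[S^1]$. By Lemma~\ref{lem:taubes}, the sum containing $\fk$ has no other non-zero term. Hence
\begin{equation}\label{eq:caps}
N(C,\fk)=N(F\times D^2,\fk)=1 .
\end{equation}

\smallskip
\emph{Step 2.} Consider $M\#_\gamma B=\ov U{}^\circ\cup_YJ$ with $\s_*=(\fk,\s_0)$. By Lemmas~\ref{lem:betti} and \ref{lem:taubes} and equations \eqref{eq:n}--\eqref{eq:B}, we have $n(M\#_\gamma B,\s_*)=1$. In particular, $\s_*|_Y=\ft$.

Suppose that $(\s_M,\s_B)=\s_*+\PD(x\times[S^1])$ also has $n=1$. The same equations give $\s_B=\s_0$ and $n(M,\s_M)=1$. The first condition implies that $x\times[S^1]$ has intersection number zero with $R$. By Lemma~\ref{lem:compare}, this means $x\cdot c=0$, so $x$ is represented by curves in $F\setminus A$. The corresponding tori lie in $M$ and have zero $\omega$--area. Therefore $c_1(\s_M)\cdot[\omega]=c_1(\fk)\cdot[\omega]$, and Lemma~\ref{lem:taubes} gives $\s_M=\fk$. So the sum again has a single non-zero term, and
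\begin{equation}\label{eq:halves}
N(\ov U{}^\circ,\s_*)=N(J,\s_*)=1 .
\end{equation}

\smallskip
\emph{Step 3.} We now reassemble these four pieces as
\[
\ov U=\ov U{}^\circ\cup_Y(F\times D^2),\qquad W=C\cup_YJ .
\]
By \eqref{eq:caps}, \eqref{eq:halves} and Proposition~\ref{pro:fibre}, each of $\ov U$ and $W$ has a twisted structure with $n=1$. By Lemma~\ref{lem:betti} and \eqref{eq:n}, its degree is non-zero. Since $W=U\cup_LB$, Proposition~\ref{pro:mult} shows that $U$ has a twisted structure of non-zero degree as well.
\end{proof}

\subsection{One 1--handle is not enough}

\begin{proposition}\label{pro:nopsc}
Let $K$ be the exterior of an embedded circle generating $\pi_1(X)$. Then the double $K\cup_\partial\ov K$ has no metric of positive scalar curvature.
\end{proposition}

\begin{proof}
Both $X$ and $\ov X$ are unions of $U$ and $\ov U$ along $L$. By Propositions~\ref{pro:both} and \ref{pro:mult}, both have twisted structures of non-zero degree. Since $\ell$ is non-trivial on the circle, $K$ is admissible, and the restrictions of these structures to $K$ and $\ov K$ have non-zero degree. They can be glued along $S^1\times S^2$. So the double has a twisted structure of non-zero degree. It also has $b^+_\ell=b^+_\ell(X)+b^-_\ell(X)>0$, and Lemma~\ref{lem:psc}(2) completes the proof.
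\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{sec:fold}, the manifolds $X$ have fundamental group $\Z/2$ and realise infinitely many Euler characteristics. Suppose that $X$ has a handle decomposition with at most one 1--handle. Since $\pi_1(X)\ne1$, there is exactly one 0--handle and one 1--handle, and their union is a neighbourhood of a generating circle. Turning the other handles upside down, the exterior $K$ is built from handles of index at most two.

The same is then true of the 5--manifold $K\times[0,1]$. Its boundary, the double of $K$, is therefore obtained from a union of 4--spheres by surgeries of codimension at least three. Such surgeries preserve the existence of a metric of positive scalar curvature \cite{GL,SY}. This contradicts Proposition~\ref{pro:nopsc}. The statement about 3--handles follows by turning the decomposition upside down.
\end{proof}

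\subsection{The multisection genus}\label{sec:invariants}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
Any of the three handlebodies in a trisection of $X$ can serve as the union of the 0-- and 1--handles. So $g(H_i)\ge2$ for all $i$. The central surface has genus $\chi(X)-2+\sum g(H_i)\ge\chi(X)+4$.

By Hambleton and Kreck \cite[Theorem C]{HK}, a closed, oriented 4--manifold with fundamental group $\Z/2$ is determined up to homeomorphism by its intersection form, its Kirby--Siebenmann invariant and its $w_2$--type. The last records whether the manifold and its universal cover are spin. Every class in $H_2(X;\Z)$ is spherical, so the intersection form is odd exactly when the universal cover is not spin. Since $X$ is smooth and has signature zero, it is homeomorphic to one of
\[
Q\,\#\,m(S^2\times S^2),\qquad Q'\,\#\,m(S^2\times S^2),\qquad Q\,\#\,m(\mathbb{C}P^2\#\ov{\mathbb{C}P^2}),
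\]
where $2m=\chi(X)-2$. Taking connected sums of trisections gives each of these a trisection with genera $(1,1,1,2m+3)$. This is minimal by \eqref{eq:rank} and the formula for the central genus.
\end{proof}

\end{document}
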